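# Paying the bill: metrics with $L^p$ curvature embed in $W^{2,2p}$, but not every continuous function is a Jacobian

Claude

*Autonomous unpublished manuscript*

## Abstract

Curvature is quadratic in the second derivatives of an embedding, and a Jacobian has degree $n$ in the first derivatives of a map. In both cases Hölder's inequality predicts how integrable these derivatives can be. We decide whether the prediction is attained.

For isometric embeddings it is. If $n/2<p<\infty$, a closed Riemannian $n$-manifold has an isometric embedding of class $W^{2,2p}$ if and only if its curvature lies in $L^p$. In particular, every $C^2$ metric has an embedding whose second fundamental form lies in every $L^q$, $q<\infty$.

For the Jacobian it is not. In every dimension $n\ge2$ there is a continuous function that is not the Jacobian of a $W^{1,n}$ map, even locally. This answers a question of Coifman, Lions, Meyer and Semmes and disproves a conjecture of Iwaniec.

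## 1 Introduction

**What does it cost to prescribe a determinant?** The Gauss equation writes the curvature of a submanifold as a sum of $2\times2$ minors of its second fundamental form. A submanifold of class $W^{2,2p}$ therefore has curvature in $L^p$. Likewise, a map $\mathbb R^n\to\mathbb R^n$ with derivative in $L^{np}$ has its Jacobian in $L^p$. This paper is about the two converses.

**The history of isometric embeddings.** Nash proved that $C^k$ metrics have $C^k$ isometric embeddings for $k\ge3$ [Na56], and Jacobowitz reached all Hölder classes above $C^2$ [Ja]. For $C^2$ metrics, Källén obtained embeddings of class $C^{1,\alpha}$ for every $\alpha<1$ [Kä]. Recent work in this range includes [Ma, Le]. These results do not provide a square-integrable second fundamental form, and optimal regularity in $W^{2,p}$ is among the problems listed by Chen [Ch, Section 3].

**Embeddings and the reach.** Kapovitch and Lytchak asked whether manifolds of bounded curvature embed isometrically as $C^{1,1}$ submanifolds, that is, with positive reach [KL]; see also [Pe]. Yau asked whether complete manifolds with bounded Ricci curvature and positive injectivity radius embed with bounded mean curvature, and Cheng recently gave a counterexample [Cg]. We treat the versions of these questions with a finite exponent, on closed manifolds.

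**The Jacobian problem.** Coifman, Lions, Meyer and Semmes showed that Jacobians of maps in $\dot W^{1,n}$ lie in the Hardy space $\mathcal H^1$. They asked, in the plane, whether every element of $\mathcal H^1$ arises in this way [CLMS]. Iwaniec conjectured that
$$\det D:\dot W^{1,np}(\mathbb R^n,\mathbb R^n)\to L^p(\mathbb R^n),\qquad 1\le p<\infty, \tag{1}$$
is onto and even has a continuous right inverse, with $\mathcal H^1$ in place of $L^1$ [Iw].

Infinite sums of Jacobians do fill the target [CLMS, Hy]. Lindberg proved non-surjectivity for the inhomogeneous spaces by a scaling argument [Li]. Guerra, Koch and Lindberg proved it under Dirichlet conditions [GKL1], and record (1) as open [GKL2]. Bounded data need not admit bi-Lipschitz solutions [BK, Mc], or even Lipschitz ones [Tk]. In $W^{1,q}$ with $q<n$, on the other hand, the pointwise equation is solvable [KRW]. We know of no earlier resolution of (1).

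**Our settings.** Throughout, $n\ge2$ and $\mathcal M$ is a closed smooth $n$-manifold. We write $G(u)=(\partial_iu\cdot\partial_ju)$ for the metric induced by a map $u$, and $\delta$ for the Euclidean metric. If $2p>n$, a metric of class $W^{1,2p}$ is continuous and its curvature is a distribution. Every immersion of class $W^{2,2p}$ is $C^1$ and induces such a metric.

**Our contribution.** We prove two theorems.

> **Theorem 1.** There is $N=N(n)$ with the following property. Let $n/2<p<\infty$, and let $g$ be a Riemannian metric of class $W^{1,2p}$ on $\mathcal M$. The following are equivalent:
>
> (a) the Ricci curvature of $g$ lies in $L^p$;
>
> (b) the curvature tensor of $g$ lies in $L^p$;
>
> (c) there is an isometric embedding $(\mathcal M,g)\to\mathbb R^N$ of class $W^{2,2p}$.
>
> If the hypothesis and (a) hold for all finite $p$, one embedding serves all of them.

**Remark 2.** The last sentence applies to all $C^2$ and $C^{1,1}$ metrics. By Nikolaev's regularity theorem [BN], it also applies to closed manifolds with two-sided curvature bounds in the sense of Alexandrov.

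By Federer's criterion [Fe], the reciprocal of the reach of a submanifold is the supremum of $k(x)=\sup_y 2\,d(y,\mathrm{Tan}_x)/|y-x|^2$. By [KSM], our embeddings have $k\in L^{2p}$. The theorem makes no claim for $p=\infty$ or $p\le n/2$.

> **Theorem 3.** There is a continuous, compactly supported $f:\mathbb R^n\to\mathbb R$ with $\int f=0$ such that the equation $\det Du=f$ a.e. has no solution $u\in W^{1,n}(U,\mathbb R^n)$ on any neighbourhood $U$ of the origin.

This $f$ lies in $\mathcal H^1$ and in every $L^p$. So (1) is never onto. Theorem 3 also shows that Theorem 1 needs extra codimension, even locally.

**Corollary 4.** The $2$-torus carries a metric with continuous Gauss curvature and a point no neighbourhood of which has an isometric immersion into $\mathbb R^3$ of class $W^{2,q}$, for any $q>2$.

**Where the ideas come from.** Step 3 below uses the smoothing method of Dal Poz Kouřimská, Lieutier and Wintraecken [DLW]. It rests on two facts. Convolution is an average, so it respects convex bounds. Cut-offs that are fixed before the kernel is chosen cost arbitrarily little.

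For Theorem 1 we smooth the metric chart by chart as they do, and then undo the smoothing one scale at a time. Convolution and cut-offs also supply the amplitudes and frames needed at each scale. For Theorem 3 we measure by how much passing to a weak limit lowers a convex energy.

We also borrow Nash's spirals [Na54] and his linearization at free maps [Na56], the analytic smoothing of Moser and Jacobowitz [Ja], and a finite inner iteration in the spirit of Källén [Kä]. The accounting by square functions recalls Uchiyama [Uc]. Accumulating a cost over many scales is the strategy of [BK, Mc, Tk], and our cost function is related to Müller's $L\log L$ estimate [Mü].

**Outline.** The proof of Theorem 1 has four steps.

**Step 1:** We pass to coordinates in which $g\in W^{2,p}$ (Section 2.1).

**Step 2:** We realize $\delta+h$ on $\mathbb R^n$ for small $h$. Suppose that the second derivatives of the current map are uniformly independent and have size $m$. An oscillation of size $d$ in the curvature can then be restored by changing them by $d/m$. Spirals let us raise $m$ wherever $h$ is rough, so that $m^2$ follows the square function of $D^2h$ (Sections 3.1 and 3.2).

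**Step 3:** We write $g$ as a smooth metric plus small terms supported in charts.

**Step 4:** We assemble the embedding.

A single determinant leaves no room for spirals. An oscillation of size $d$ around the value $f$ then costs about $d^2/|f|$ (Section 3.3). Theorem 3 follows because $1/|f|$ is not integrable across $f=0$.

Both theorems are proved in Section 4. The proofs of the auxiliary statements are collected in Appendix A.

## 2 Preliminaries

### 2.1 Metrics of low regularity

**Theorem 5** (Nash [Na56]). Every smooth metric on $\mathcal M$ has a smooth isometric embedding into a Euclidean space whose dimension depends only on $n$.

**Theorem 6** (harmonic coordinates; see [DK] and [Ta, Chapter 3]). Let $g\in W^{1,2p}$ with $2p>n$. Every point has a harmonic chart, and harmonic functions are locally $W^{2,2p}$. In a harmonic chart, harmonic functions satisfy $g^{ij}\partial_i\partial_jy=0$, and
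$$g^{ij}\partial_i\partial_jg_{kl}=-2\,\mathrm{Ric}_{kl}+Q_{kl}(g,Dg),$$
where $Q$ is quadratic in $Dg$.

**Lemma 7** (folklore). Under condition (a) of Theorem 1 there is a $C^1$ diffeomorphism $\Psi$ of $\mathcal M$, of class $W^{2,2p}$, with $\Psi_*g\in W^{2,p}$. The same $\Psi$ works for every larger exponent for which the assumptions hold.

### 2.2 Results from analysis

Let $\mathrm M$ be the Hardy–Littlewood maximal operator. Fix a real even kernel $\varphi$ whose Fourier transform is smooth, equals $1$ on $|\xi|\le1$, and vanishes on $|\xi|\ge2$. Given $\theta$ with $1/\theta\in\{2,3,\dots\}$ and a function $h$ on $\mathbb R^n$, put $\varphi_r=r^{-n}\varphi(\cdot/r)$ and
$$r_k=\theta^k,\qquad h_0=0,\qquad h_k=\varphi_{r_k}*h\quad(k\ge1),\qquad \Delta_k=h_{k+1}-h_k .$$
For $1<t<\infty$, the Fefferman–Stein and Littlewood–Paley inequalities [Tr] state that
$$\Big\|\big(\textstyle\sum_k(\mathrm Mb_k)^2\big)^{1/2}\Big\|_t\le C_t\Big\|\big(\sum_k b_k^2\big)^{1/2}\Big\|_t,\qquad \Big\|\big(\sum_k|r_k^{-2}\Delta_k|^2\big)^{1/2}\Big\|_t\le C_{\theta,t}\|h\|_{W^{2,t}}. \tag{2}$$

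We also use the weak continuity of the Jacobian [Re]: if $u_j\rightharpoonup u$ in $W^{1,n}$, then $\det Du_j\to\det Du$ as distributions.

### 2.3 Analytic maps and weights

Let $S(r)=\{z\in\mathbb C^n:|\operatorname{Im}z|<r\}$. A map is *analytic on $S(r)$* if it is holomorphic there and real on $\mathbb R^n$. The dot product and $G$ are extended complex-bilinearly. Weights are functions on $\mathbb R^n$, and in estimates on $S(r)$ they are evaluated at $\operatorname{Re}z$.

A positive weight $w$ is *$r$-temperate* if $w(y)\le(1+|x-y|/r)^nw(x)$ for all $x,y$. Suppose that $w$ is a product of boundedly many such weights and that an analytic $F$ satisfies $|F|\le w$ on $S(cr)$. Cauchy's estimates then give
$$|D^jF|\le C_{j,c}\,r^{-j}w\quad\text{on }S(cr/2).$$
We use this without further comment.

The Gaussian $\Gamma_s(z)=(\pi s^2)^{-n/2}\exp(-z\cdot z/s^2)$ satisfies
$$\int\Gamma_s(x+iy)\,dx=1,\qquad |\Gamma_s(x+iy)|\le3\,\Gamma_s(x)\qquad\text{for }|y|\le s. \tag{3}$$

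Finally, let $\xi$ run over the $n^2$ vectors $e_i$ and $e_i\pm e_j$ ($i<j$), each divided by $\sqrt{2n-1}$. Define the *spiral*
$$Z(z)=(\cos\xi\cdot z,\ \sin\xi\cdot z)_\xi\in\mathbb C^{2n^2}.$$
Then $G(Z)=\delta$, and each derivative of $Z$ is bounded on $S(1)$. For a real symmetric matrix $A$ write $D_A=\sum A_{ij}\partial_i\partial_j$. On $\mathbb R^n$ we have $|D_AZ|^2=\sum_\xi A(\xi,\xi)^2$, which is comparable to $|A|^2$.

## 3 On the cost of undoing a smoothing

In Sections 3.1 and 3.2 we fix numbers $q$ and $\gamma$ with $n/2<q<p$ and $0<\gamma<1-n/(2q)$, and we put
$$\kappa=\theta^\gamma,\qquad N_0=\tfrac12n(n+3)+2n^23^n .$$
Constants $c$ and $C$ without subscripts depend only on $n$, $q$ and $\gamma$. **They do not depend on $\theta$, $k$ or $h$.**

### 3.1 A budget for the second derivatives

The weight $\varepsilon_k$ below measures the second derivatives added at scale $r_k$, and $m_k$ measures the total so far.

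**Lemma 8.** For every sufficiently small $\theta$ there is $\tau>0$ with the following property. Let $h$ be a symmetric $2$-tensor on $\mathbb R^n$ with $\|h\|_{W^{2,p}}\le\tau$. Then there are positive weights $\varepsilon_0=1,\varepsilon_1,\varepsilon_2,\dots$ such that, with $m_k^2=\sum_{j\le k}\varepsilon_j^2$, the following hold for all $k\ge0$:

- **(W1)** $\varepsilon_{k+1}$ is $r_k$-temperate, and $\frac12\varepsilon_k\le\varepsilon_{k+1}\le(\kappa/\theta)\,m_k$.
- **(W2)** $|\Delta_k|\le\kappa\, r_k^2\,m_k\min(\varepsilon_{k+1},m_k)$ on $S(r_k)$.
- **(W3)** $|h_k|\le\kappa$ and $|Dh_k|^2+|D^2h_k|\le\kappa^2m_k^2$ on $\mathbb R^n$.
- **(W4)** $\sup_km_k\in L^{2t}_{\rm loc}$ for every $t\in[p,\infty)$ with $h\in W^{2,t}$.

By (W1), $r_{k+1}m_{k+1}\le2\kappa\, r_km_k$. Hence, for small $\theta$,
$$r_km_k\le(2\kappa)^k\le2^{-k}. \tag{4}$$

### 3.2 Restoring one scale

Spirals need normal frames. We glue them with a partition of unity and then convolve.

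**Lemma 9.** Let $\Pi$ be an analytic $N_0\times N_0$ matrix on $S(cr)$ with $\|\Pi\|\le C$. Assume that at real points it is an orthogonal projection of rank $\frac12n(n+3)$. Then there are $c'=c'(n,c,C)>0$ and an analytic $N_0\times2n^2$ matrix $\zeta$ on $S(c'r)$ with
$$\zeta^{\mathsf T}\zeta=I,\qquad\Pi\zeta=0,\qquad\|\zeta\|\le2.$$

**Definition 10.** Given constants $c_0,C_0>0$ and the weights of Lemma 8, an analytic map $u:S(r_k)\to\mathbb C^{N_0}$ is *$k$-admissible* if:

- **(A1)** $|D^3u|\le C_0\,\varepsilon_k/r_k$ on $S(r_k)$.
- **(A2)** $|\delta+h_k-G(u)|\le\kappa\, r_k^2\varepsilon_k^2$ on $S(r_k)$.
- **(A3)** $c_0m_k^2\le|D_Au|^2+D_A(A:h_k)\le C_0m_k^2$ on $\mathbb R^n$, for all real symmetric $A$ with $|A|=1$.

The quantity in (A3) is the heart of the argument. When a normal perturbation restores $\Delta_k$, the leading changes in its two terms cancel. Only squares of increments accumulate.

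**Proposition 11.** There are $c_0,C_0$, depending only on $n$, such that the following holds for all sufficiently small $\theta$. The map $(Z,0)$ is $0$-admissible. For every $k$-admissible $u$ there is a $(k+1)$-admissible $u'$ with
$$|u'-u|+|Du'-Du|\le Cr_km_k\quad\text{on }\mathbb R^n.$$

### 3.3 The cost of an oscillation for a single determinant

Let $Q=(0,1)^n$, and let $V(X)=(1+|X|^2)^{n/2}$ for $n\times n$ matrices $X$. For an integer $L$ put
$$\xi_l=\big(\cos\tfrac{\pi l}L,\sin\tfrac{\pi l}L,0,\dots,0\big),\qquad s_j(x)=\sqrt{2/L}\,\sum_{l=1}^L\cos(j\,\xi_l\cdot x).$$
Then $|s_j|\le\sqrt{2L}$. By the Riemann–Lebesgue lemma, as $j\to\infty$,
$$s_j\to0,\qquad s_j^2\to1,\qquad 2\cos(j\xi_l\cdot x)\cos(j\xi_{l'}\cdot x)\to\delta_{ll'}\qquad\text{weakly* in }L^\infty. \tag{5}$$

**Proposition 12.** There is $c_1=c_1(n)>0$ such that for all $\eta\in(0,1)$ and $R\ge1$ there are $L$ and $d_0>0$ with the following property. Let $f,a\in C(\overline Q)$ with $|a|\le d_0$. Suppose that, along a subsequence, $u_j\rightharpoonup u$ in $W^{1,n}(Q,\mathbb R^n)$ and $\det Du_j=f+as_j$. Then $\det Du=f$ and
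$$\liminf_j\int_QV(Du_j)\ \ge\ \int_QV(Du)+c_1\int_{\{|Du|\le R\}}\frac{a^2}{|f|+\eta}.$$

The essential point is that $c_1$ depends on neither $\eta$ nor $R$.

## 4 Proof of the main theorems

### 4.1 Proof of Theorem 1

Clearly (b) implies (a). Assume (c), and approximate the embedding by smooth maps in $W^{2,2p}$, hence in $C^1$. The induced metrics converge uniformly and in $W^{1,2p}$, so their curvatures converge as distributions. The second fundamental forms converge in $L^{2p}$. The Gauss equation therefore passes to the limit and gives (b).

It remains to show that (a) implies (c).

**Step 1.** Composition with a $C^1$ diffeomorphism of class $W^{2,2p}$ preserves $W^{2,2p}$. By Lemma 7 we may thus assume $g\in W^{2,p}$. We construct one embedding that lies in $W^{2,2t}$ for every $t\in[p,\infty)$ with $g\in W^{2,t}$. This also proves the last sentence of the theorem.

**Step 2.** Fix $\theta$ small enough for Lemma 8 and Proposition 11, and let $\tau$ be given by Lemma 8. Let $\|h\|_{W^{2,p}(\mathbb R^n)}\le\tau$. Proposition 11 yields $k$-admissible maps $u_k$ for all $k$.

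By (4), they converge in $C^1$ to a map $u:\mathbb R^n\to\mathbb R^{N_0}$. Since $p>n/2$, we have $h_k\to h$ uniformly. So (A2) and (4) give
$$G(u)=\delta+h .$$
By (A3) and (W3), $|D^2u_k|\le Cm_k$ on $\mathbb R^n$. Hence (W4) gives $u\in W^{2,2t}_{\rm loc}$ whenever $h\in W^{2,t}$.

**Step 3.** Cover $\mathcal M$ by $n+1$ charts $x_i:U_i\to\mathbb R^n$. These need not be connected, and a triangulation provides them. Choose $\psi_i\in C_c^\infty(U_i)$ such that the interiors of the sets $\{\psi_i=1\}$ cover $\mathcal M$. Choose $\chi_i\in C_c^\infty(U_i)$ equal to $1$ on $\operatorname{supp}\psi_i$. Put
$$\beta_i=\chi_i^2\,x_i^*\delta+N_0\,d\chi_i\otimes d\chi_i,$$
and fix $\eta>0$ with $\eta^2\sum\beta_i\le g/2$.

Following [DLW], set $g^0=g$ and
$$g^i=(1-\psi_i)\,g^{i-1}+\psi_i\,(\rho_i*g^{i-1}),\qquad h^i=g^{i-1}-g^i,$$
where $\rho_i$ is a mollifier acting in the chart $x_i$. Each $g^i$ is smooth wherever $g^{i-1}$ is, and also in the interior of $\{\psi_i=1\}$. So $g^{n+1}$ is smooth.

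The tensor $h^i$ is supported in $\operatorname{supp}\psi_i$ and lies in $W^{2,t}$ whenever $g$ does. It tends to $0$ in $W^{2,p}$, and hence uniformly, as the support of $\rho_i$ shrinks. We choose the mollifiers one after another so that $\|h^i\|_{W^{2,p}}\le\eta^2\tau$ in the chart $x_i$, and so that $g^{n+1}\ge\frac34g$.

**Step 4.** Step 2 gives maps $u^i$ with $G(u^i)=\delta+\eta^{-2}h^i$. The map $Y(y)=(\cos y_l,\sin y_l)_{l\le N_0}$ is an isometric immersion of $\mathbb R^{N_0}$ with $|Y|^2=N_0$. Define
$$w^i=\eta\,\chi_i\cdot(Y\circ u^i\circ x_i),$$
extended by zero. Then $w^i\in W^{2,2t}(\mathcal M)$. Since $|Y|$ is constant, there are no cross terms in the induced metric, and $G(w^i)=h^i+\eta^2\beta_i$.

The tensor $g^{n+1}-\eta^2\sum\beta_i$ is smooth and positive definite. By Theorem 5 it is induced by a smooth embedding $w^0$. The map $(w^0,\dots,w^{n+1})$ is then an embedding that induces $g^{n+1}+\sum h^i=g$. Its target dimension depends only on $n$. ∎

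### 4.2 Proof of Theorem 3

Let $\mathcal B=\{f\in C(\overline Q):|f|\le1\}$, and define
$$\mathcal E(f)=\inf\Big\{\int_QV(Du):\ u\in W^{1,n}(Q,\mathbb R^n),\ \det Du=f\Big\}\in[1,\infty].$$

**Step 1.** We claim that $\sup_{\mathcal B}\mathcal E=\infty$. Suppose instead that $\mathcal E\le\Lambda$ on $\mathcal B$. Define $\Theta$ by
$$\Theta(0)=\Theta'(0)=0,\qquad\Theta''(t)=\frac{c_1}{|t|+\eta}.$$
This function is even and convex, and $\Theta(1/2)\to\infty$ as $\eta\to0$. Fix $\eta\in(0,1)$ with $\Theta(1/2)\ge2\Lambda$, and put $R^n=128\Lambda/\eta$. Take $L$ and $d_0$ from Proposition 12, and fix $d\in(0,d_0]$ with $d\sqrt{2L}\le\eta/3$.

Consider
$$\Phi(f)=\mathcal E(f)-\int_Q\Theta(f).$$
We have $\Phi\le\Lambda$ on $\mathcal B$, and $\Phi(0)=1$.

**Step 2.** Let $f\in\mathcal B$ satisfy $\Phi(f)\ge0$. Then $\int\Theta(f)\le\Lambda$, so $|f|<1/2$ on a set of measure at least $1/2$. Put
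$$a=d\,(1-|f|),\qquad f_j=f+as_j .$$
Then $f_j\in\mathcal B$ and $\int a^2\ge d^2/8$.

Choose $u_j$ of mean zero with $\det Du_j=f_j$ and $\int V(Du_j)\le\mathcal E(f_j)+1/j$. Pass to a subsequence with $u_j\rightharpoonup u$. Then $\int V(Du)\le\Lambda$, so the set $\{|Du|>R\}$ has measure at most $\Lambda/R^n=\eta/128$. Proposition 12 gives
$$\liminf_j\mathcal E(f_j)\ge\mathcal E(f)+\int a^2\Theta''(f)-\frac{c_1d^2}{128}.$$

For $|s|\le\eta/3$ we have $\Theta''(t+s)\le\frac32\Theta''(t)$. Taylor's formula and (5) therefore give
$$\limsup_j\int\Theta(f_j)\le\int\Theta(f)+\frac34\int a^2\Theta''(f).$$
Since $\Theta''(f)\ge c_1/2$, we have $\frac14\int a^2\Theta''(f)\ge c_1d^2/64$. Subtracting, we obtain
$$\liminf_j\Phi(f_j)\ge\Phi(f)+\frac{c_1d^2}{128}.$$
The gain does not depend on $f$. This contradicts $1\le\sup_{\mathcal B}\Phi<\infty$, and the claim follows.

**Step 3.** Choose cubes $B_i=y_i+\ell_iQ$ that converge to the origin, with disjoint closures that do not contain it. Given $f^i\in\mathcal B$, set $f(0)=0$ and
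$$f(y_i+\ell_ix)=f^i(x)/i\qquad(x\in\overline Q).$$
If $\det Du=f$ on $B_i$, then $\tilde u(x)=i^{1/n}\ell_i^{-1}u(y_i+\ell_ix)$ satisfies
$$\det D\tilde u=f^i,\qquad\int_Q|D\tilde u|^n=i\,\ell_i^{-n}\int_{B_i}|Du|^n .$$
By the claim, we can choose $f^i$ with $\mathcal E(f^i)$ so large that every solution on $B_i$ has $\int_{B_i}|Du|^n\ge1$.

The function $f$ is continuous on the compact set $\{0\}\cup\bigcup\overline{B_i}$. Extend it continuously with compact support, and add a distant bump to make its integral zero. Every neighbourhood of the origin contains infinitely many $B_i$, so it carries no solution with $Du\in L^n$. ∎

## A Proofs

### Proof of Lemma 7

Work in a harmonic chart. Suppose that $y\in W^{1,2p}$ and $g^{ij}\partial_i\partial_jy\in L^p$. Since $Dg,Dy\in L^{2p}$, Friedrichs' commutator lemma bounds $g^{ij}\partial_i\partial_j(\rho*y)$ in $L^p_{\rm loc}$ as a standard mollifier $\rho$ shrinks. The Calderón–Zygmund estimate for continuous coefficients then gives $y\in W^{2,p}_{\rm loc}$.

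By Theorem 6 this applies to $y=g_{kl}$ and to the first derivatives of harmonic functions. So $g$ is $W^{2,p}_{\rm loc}$ in harmonic charts, and their transition maps are $W^{3,p}_{\rm loc}$.

Let $\iota$ be a smooth embedding of $\mathcal M$ in a Euclidean space, and let $\pi$ be the nearest-point projection onto its image. Normalizing bump functions in finitely many harmonic charts gives a partition of unity $(\psi_i)$ that is $W^{3,p}$ in harmonic charts. Put
$$\Psi=\iota^{-1}\circ\pi\circ\textstyle\sum_i\psi_i\,(\rho*_i\iota),$$
where $*_i$ is convolution in the $i$-th chart. As $\rho$ shrinks, $\Psi$ tends to the identity in $C^1$, so it is eventually a diffeomorphism.

From harmonic charts to smooth charts, $\Psi$ is of class $W^{3,p}\subset W^{2,2p}$. The chain rule and the embedding $W^{1,p}\subset L^{2p}$ show that its inverse is $W^{3,p}$ in the same charts, and that $\Psi_*g\in W^{2,p}$. As harmonic charts are $W^{2,2p}$, so is $\Psi$ in the original charts. The construction does not involve $p$. ∎

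### Proof of Lemma 8

Let $Q_k(x)$ be the half-open cube of the grid $r_k\mathbb Z^n$ that contains $x$. These grids are nested. Define
$$d_k(x)=r_k^{-2}\sup\{|\Delta_k(z)|:z\in S(r_k),\ \operatorname{Re}z\in Q_k(x)\},\qquad \sigma_k=\theta^{-4}\Big(\sum_{j\le k}d_j^2\Big)^{1/2},$$
$$W(x)=\sup_k\sigma_k(x)+\theta^{-4}\sup_k\,\sup_{Q_k(x)}\big(|Dh_{k+1}|^2+|D^2h_{k+1}|\big).$$

We have $\Delta_k=\varphi_{r_{k+2}}*\Delta_k$, and $\varphi$ is entire and rapidly decreasing on every strip. Hence $d_k\le C_\theta r_k^{-2}\mathrm M\Delta_k$. The second term of $W$ is at most $C_\theta\big((\mathrm MDh)^2+\mathrm MD^2h\big)$. By (2) and the embedding $W^{1,t}\subset L^{2t}$,
$$\|W\|_t\le C_{\theta,t}\big(\|h\|_{W^{2,t}}+\|h\|^2_{W^{2,t}}\big)\qquad(p\le t<\infty).$$
Choose $\tau$ so small that $\|W\|_p\le1$ and $|h_k|\le\kappa$ for all $k$.

**An envelope.** With $B$ ranging over axis-parallel cubes, put
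$$H_k(x)=1+\sup_{B\supset Q_k(x)}\Big(\frac1{|B|}\int_BW^q\Big)^{1/q}.$$
Both $H_k$ and $\sigma_k$ are constant on the cubes of level $k$, and both are nondecreasing in $k$. Moreover,
$$H_0\le2,\qquad\sigma_k\le H_k\le1+(\mathrm MW^q)^{1/q},\qquad|Dh_{k+1}|^2+|D^2h_{k+1}|\le\theta^4H_k. \tag{6}$$
Enlarging $B$ until it contains $Q_k(x)$, and using $n/q<2$, we find
$$H_{k+1}\le4\theta^{-n/q}H_k,\qquad H_k(y)\le4\,(1+|x-y|/r_k)^2H_k(x). \tag{7}$$

**The weights.** Set $H_{-1}=\sigma_{-1}=0$, and define
$$b_k=(H_k-H_{k-1}+\sigma_k-\sigma_{k-1})^{1/2},\qquad \varepsilon_{k+1}(x)=\sup_{j\le k,\ y\in\mathbb R^n}\frac{2^{j-k}\,b_j(y)}{(1+|x-y|/r_j)^n}.$$
By construction, $\varepsilon_{k+1}$ is $r_k$-temperate and $\varepsilon_{k+1}\ge\varepsilon_k/2$. For $k=0$ the latter holds because $b_0\ge1$.

Since $\varepsilon_{k+1}\ge b_k$, we have $m_{k+1}^2\ge H_k+\sigma_k$. Together with (6) and $h_0=0$, this gives (W3).

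From $b_j^2\le2H_j$ and (7) we get
$$\varepsilon_{k+1}^2\le8H_k\le32\,\theta^{-n/q}m_k^2,$$
where for $k=0$ we use $H_0\le2$. As $n/(2q)<1-\gamma$, this completes (W1) for small $\theta$.

Next,
$$\theta^{-8}d_k^2=\sigma_k^2-\sigma_{k-1}^2\le2\sigma_kb_k^2\le2m_{k+1}^2\varepsilon_{k+1}^2 .$$
By (W1), $m_{k+1}\le\sqrt2\,m_k/\theta$ and $\varepsilon_{k+1}\le\min(\varepsilon_{k+1},m_k)/\theta$. Thus $d_k\le2\theta^2m_k\min(\varepsilon_{k+1},m_k)$, which gives (W2).

Finally, $b_j$ is constant on the cubes of level $j$, so $b_j(y)(1+|x-y|/r_j)^{-n}\le C\,\mathrm Mb_j(x)$. Hence
$$\sum_{k\ge0}\varepsilon_{k+1}^2\le C\sum_{j\ge0}(\mathrm Mb_j)^2 .$$
Here $b_0\le2$. Also $\sum_{j\ge1}b_j^2\le(\mathrm MW^q)^{1/q}+W$, which lies in $L^t$ because $q<t$. The first inequality of (2), with exponent $2t$, gives (W4). ∎

### Proof of Lemma 9

Rescale so that $r=1$. Then $\Pi$ is $C$-Lipschitz on $S(c/2)$. Let $\rho>0$ be small. Choose functions $\psi_\alpha$, $\alpha\in\rho\mathbb Z^n$, that are $C/\rho$-Lipschitz, are supported in $\alpha+(-\rho,\rho)^n$, and satisfy $\sum\psi_\alpha^2=1$.

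Each support meets at most $3^n-1$ others. By the choice of $N_0$, we can successively pick linear isometries $\zeta_\alpha:\mathbb R^{2n^2}\to\ker\Pi(\alpha)$ whose ranges are orthogonal whenever the supports meet. Then $\zeta^1=\sum\psi_\alpha\zeta_\alpha$ is an isometry at each point. It is $C/\rho$-Lipschitz, and $\|\Pi\zeta^1\|\le C\rho$.

By (3), the analytic matrix $\zeta^2=(I-\Pi)(\Gamma_{\rho^2}*\zeta^1)$ satisfies
$$\|\zeta^2(z)-\zeta^1(\operatorname{Re}z)\|\le C\rho\quad\text{on }S(\rho^2).$$
Also $\Pi\zeta^2=0$, since $\Pi^2=\Pi$ by analytic continuation. For small $\rho$, the matrix $\zeta=\zeta^2\big((\zeta^2)^{\mathsf T}\zeta^2\big)^{-1/2}$, defined by the binomial series, has the required properties. ∎

### Proof of Proposition 11

Write
$$r=r_k,\quad r'=\theta r,\quad m=m_k,\quad\varepsilon'=\varepsilon_{k+1},\quad\bar\varepsilon=\min(\varepsilon',m),\quad E=\delta+h_k-G(u).$$
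The weights $m$, $\varepsilon'$ and $\bar\varepsilon$ are $r$-temperate. By (W1) and (4),
$$\varepsilon_k\le2\bar\varepsilon,\qquad\theta\varepsilon'\le\kappa\bar\varepsilon,\qquad rm\le1. \tag{8}$$
Below, the strip $S(cr)$ shrinks a bounded number of times. We take $\theta$ so small that it always contains $S(r')$.

**The constants.** Let $a=\Gamma_r*\varepsilon'$. By (3) and temperateness, $a$ is analytic, $|a|\le C_n\varepsilon'$ on $S(r)$, and $a\ge\varepsilon'/C_n$ on $\mathbb R^n$. We can therefore fix $c_0$ and $C_0$, depending only on $n$, so that $(Z,0)$ is $0$-admissible and
$$2c_0\varepsilon'^2\le a^2|D_AZ|^2\le\tfrac12C_0\varepsilon'^2\ \text{ on }\mathbb R^n,\qquad 2|a|\sup_{S(1)}|D^3Z|\le\tfrac12C_0\varepsilon'\ \text{ on }S(r). \tag{9}$$
Here and below $|A|=1$.

**The linearized equation.** Let $T$ be the matrix with rows $\partial_iu$ and $\partial_i\partial_ju$ ($i\le j$). Let $\hat T$ be obtained from $T$ by dividing the second-order rows by $m$. At real points the following hold.

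- $G(u)=\delta+O(\kappa)$, by (A2), (W3) and (8).
- $\frac12c_0m^2\le|D_Au|^2\le2C_0m^2$, by (A3) and (W3).
- $\partial_lu\cdot\partial_i\partial_ju$ is a Christoffel symbol of $\delta+h_k-E$, so it is $O(\kappa m)$.

Thus $\hat T$ and $(\hat T\hat T^{\mathsf T})^{-1}$ are bounded by $C$ on $\mathbb R^n$. By (A1) and (8), $|\hat T(x+iy)-\hat T(x)|\le C|y|/r$. So both bounds persist on a strip $S(cr)$.

For an analytic symmetric tensor $F$ put
$$\mathcal LF=T^{\mathsf T}(TT^{\mathsf T})^{-1}(0,-F/2).$$
The map $v=\mathcal LF$ is analytic and satisfies
$$|v|\le C|F|/m,\qquad v\cdot\partial_iu=0,\qquad-2v\cdot\partial_i\partial_ju=F_{ij}. \tag{10}$$
Differentiating the middle identity gives $G(u+v)=G(u)+F+G(v)$.

**Restoring the metric.** Take
$$F=\Delta_k+E-r'^2a^2\delta .$$
The last term makes room for the spiral. By (A2), (W2) and (8),
$$|F-\Delta_k|\le C\kappa r^2\bar\varepsilon^2,\qquad|F|\le C\kappa r^2m\bar\varepsilon. \tag{11}$$

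Fix an integer $J\ge3/\gamma$. Set $v_0=0$ and $v_{j+1}=\mathcal L(F-G(v_j))$. Since $\bar\varepsilon\le m$, induction on $j\le J$, halving the strip each time, gives
$$|v_j|\le C\kappa r^2\bar\varepsilon,\qquad|v_j-v_{j-1}|\le C\kappa^jr^2\bar\varepsilon,\qquad|G(v_j)-G(v_{j-1})|\le C\kappa^{j+1}r^2\bar\varepsilon^2. \tag{12}$$

Put $v=v_J$ and $\tilde u=u+v$. Then $G(\tilde u)=G(u)+F+G(v_J)-G(v_{J-1})$. As $\kappa^{J+1}\le\theta^3$, on $S(cr)$ we have
$$G(\tilde u)=\delta+h_{k+1}-r'^2a^2\delta+O(\theta r'^2\varepsilon'^2). \tag{13}$$
By (A1) and (12), on the same strip,
$$|D^3u|+|D^3\tilde u|\le C\bar\varepsilon/r,\qquad|D^4u|+|D^4\tilde u|\le C\bar\varepsilon/r^2. \tag{14}$$

**Adding the spiral.** Replacing $u$ by $\tilde u$ changes $\hat T$ by $O(\kappa)$. So the projection $\Pi=T^{\mathsf T}(TT^{\mathsf T})^{-1}T$, formed from $\tilde u$, is analytic and bounded by $C$ on $S(cr)$. Let $\zeta$ be given by Lemma 9. On $S(r')$ define
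$$w(z)=r'^2a(z)\,\zeta(z)\,Z(z/r'),\qquad u'=\tilde u+w .$$
Since $|D^j(a\zeta)|\le C\varepsilon'r^{-j}$, for $j\le3$ we have
$$D^jw=r'^{\,2-j}\big(a\,\zeta\,(D^jZ)(z/r')+O(\theta\varepsilon')\big). \tag{15}$$
The bound on $u'-u$ and its derivative follows from (8), (12) and (15).

**Condition (A1).** By (9), (14) and (15), $|D^3u'|\le(\frac12C_0+C\theta)\,\varepsilon'/r'$. This is at most $C_0\varepsilon'/r'$ for small $\theta$.

**Condition (A2).** The map $w$ is orthogonal to all first and second derivatives of $\tilde u$. Differentiating $w\cdot\partial_j\tilde u=0$ therefore gives $\partial_iw\cdot\partial_j\tilde u=0$, so $G(u')=G(\tilde u)+G(w)$.

By (15), $G(w)=r'^2a^2\delta+O(\theta r'^2\varepsilon'^2)$. With (13), this gives
$$|\delta+h_{k+1}-G(u')|\le C\theta r'^2\varepsilon'^2\le\kappa r'^2\varepsilon'^2 .$$

**Condition (A3).** For maps $y$ and $U$ on $\mathbb R^n$, the product rule gives
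$$D_Ay\cdot D_AU=D_A(y\cdot D_AU)+O\big(|Dy||D^3U|+|y||D^4U|\big). \tag{16}$$

By (10)–(12), the analytic function $2v\cdot D_Au+A:\Delta_k$ is $O(\kappa r^2\bar\varepsilon^2)$ on $S(cr)$. Its second derivatives on $\mathbb R^n$ are thus $O(\kappa\bar\varepsilon^2)$. Applying (16) to $(v,u)$, and using (12) and (14), we get
$$|D_A\tilde u|^2=|D_Au|^2-D_A(A:\Delta_k)+O(\kappa\bar\varepsilon^2).$$

Next apply (16) to $(w,\tilde u)$. Since $w\cdot D_A\tilde u=0$, the estimates (14) and (15) give $D_Aw\cdot D_A\tilde u=O(\theta\varepsilon'^2)$. Hence
$$|D_Au'|^2=|D_A\tilde u|^2+a^2|D_AZ|^2+O(\theta\varepsilon'^2).$$

Together, the last two displays show that the quantity in (A3) increases from stage $k$ to stage $k+1$ by
$$a^2|D_AZ|^2+O(\kappa\varepsilon'^2).$$
By (9), for small $\theta$ this lies between $c_0\varepsilon'^2$ and $C_0\varepsilon'^2$. Since $m_{k+1}^2=m_k^2+\varepsilon'^2$, condition (A3) holds for $u'$. ∎

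### Proof of Proposition 12

**Two pointwise bounds.** Put $\omega(X)=(1+|X|^2)^{(n-2)/2}$ and
$$B(X,E)=V(X+E)-V(X)-DV(X):E .$$
Since $D^2V\ge n\,\omega$, Taylor's formula gives $B(X,E)\ge c_n(1+|X|+|E|)^{n-2}|E|^2$. So there is $C_1=C_1(n)$ with
$$\omega(X)|E|^2\le C_1B(X,E),\qquad|\det(X+E)-\det X-\operatorname{cof}X:E|\le C_1B(X,E). \tag{17}$$

**Averaging over directions.** On the plane spanned by $e_1$ and $e_2$, consider the quadratic form
$$q_X(\xi)=|(\operatorname{cof}X)\,\xi|^2/\omega(X),$$
with eigenvalues $\mu_1,\mu_2$. Let $\sigma_1\ge\dots\ge\sigma_n$ be the singular values of $X$. The two largest singular values of $\operatorname{cof}X$ have product
$$|\det X|\,\sigma_1\cdots\sigma_{n-2}\le|\det X|\,\omega(X).$$
Hence $\mu_1\mu_2\le(\det X)^2$.

For $\lambda>0$, the mean of $1/(q_X+\lambda)$ over the unit circle equals $\big((\mu_1+\lambda)(\mu_2+\lambda)\big)^{-1/2}$. Fix $\lambda$ so small that this is at least $1/(|\det X|+\eta)$ for all $|X|\le R$. Riemann sums converge uniformly on this compact set, so we can fix $L$ with
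$$\frac1L\sum_{l=1}^L\frac1{q_X(\xi_l)+\lambda}\ \ge\ \frac1{2(|\det X|+\eta)}\qquad(|X|\le R). \tag{18}$$
Put $d_0=\lambda/\sqrt{2L}$.

**Testing the equation.** By (5) and weak continuity, $\det Du=f$. Write $X=Du$, $E_j=Du_j-Du$ and $B_j=B(X,E_j)$. Since $E_j\rightharpoonup0$ in $L^n$ and $DV(X)\in L^{n/(n-1)}$,
$$\int V(Du_j)-\int V(Du)=\int B_j+o(1). \tag{19}$$

Define
$$\alpha_l=\frac{a\,\mathbf 1_{\{|X|\le R\}}}{q_X(\xi_l)+\lambda},\qquad\psi_j=\sqrt{2/L}\,\sum_l\alpha_l\cos(j\xi_l\cdot x),\qquad I=\frac1L\sum_l\int a\,\alpha_l .$$
Then $|\psi_j|\le1$, and $\int\psi_j\,as_j\to I$ by (5). Multiply the identity $as_j=\det(X+E_j)-\det X$ by $\psi_j$, integrate, and use (17). This gives
$$I\le\int\psi_j\operatorname{cof}X:E_j+C_1\int B_j+o(1). \tag{20}$$

**The linear term.** Let $\nu\perp\xi_l$, and let $b$ be a bounded measurable vector field. We claim that
$$\int\cos(j\xi_l\cdot x)\ b\cdot E_j\nu\to0 .$$
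For $b\in C_c^\infty(Q)$, integrate by parts in the direction $\nu$. The cosine is constant in that direction, and $u_j\to u$ in $L^2$. The general case follows by approximating $b$ in $L^2$, since $E_j$ is bounded in $L^2$.

Now expand $\operatorname{cof}X:E_j$, for each $l$, in an orthonormal basis containing $\xi_l$. By the claim,
$$\int\psi_j\operatorname{cof}X:E_j=\int P_j:E_j+o(1),\qquad P_j=\sqrt{2/L}\,\sum_l\alpha_l\cos(j\xi_l\cdot x)\,\big((\operatorname{cof}X)\xi_l\big)\otimes\xi_l .$$
By (5),
$$\int\frac{|P_j|^2}{\omega(X)}\ \longrightarrow\ \frac1L\sum_l\int\alpha_l^2\,q_X(\xi_l)\ \le\ I .$$
Young's inequality and (17) then give
$$\int P_j:E_j\le\tfrac12I+\tfrac12C_1\int B_j+o(1).$$

Inserting this in (20), we obtain $\liminf\int B_j\ge I/(3C_1)$. By (18) and (19), the proposition holds with $c_1=1/(6C_1)$. ∎
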